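# Deterministic dynamic dictionaries take $(\log\log n)^{1+o(1)}$ cell probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a deterministic linear-space dictionary for $n$ keys from a universe of size $n^{1+\Theta(1)}$ needs $\Omega(\log\log n)$ amortized cell probes per operation, with words of $\Theta(\log n)$ bits. The previous lower bound was $\Omega(\log\log\log n)$. We also show that $O((\log\log n)^{1+\eta})$ probes suffice for every fixed $\eta>0$. The previous upper bound was $O((\log\log n)^2/\log\log\log n)$. The lower bound follows from a trade-off between lookup time and writes per insertion, which we show to be optimal.

## 1. Introduction

A dictionary maintains a set of at most $n$ keys from $[u]=\{0,\dots,u-1\}$ under insertions and membership lookups. Linear space and constant time are possible for a static set [FKS], and for a dynamic set with randomization [DKM+]. The cost of removing the randomness is a long-standing question, and it appears on Pătraşcu's list of open problems [Tho].

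We work in the cell-probe model. The memory has $s$ cells of $w$ bits, with $2\le n\le s\le 2^w$, and fixed initial contents. No other state survives between operations, and computation is free. The *standard setting* is $u=n^{1+\Theta(1)}$, $w=\Theta(\log n)$ and $s=O(n)$. Logarithms are binary.

### Previous results

Dietzfelbinger et al. [DKM+] and Sundar [Sun] proved lower bounds for restricted classes of hashing schemes. For unrestricted deterministic dictionaries, Yingchareonthawornchai and Zuzic [YZ] recently proved an amortized lower bound of $\Omega(\log\log\log n)$, with $u=n^2$ and linear space. They also showed that constant lookup time forces polynomial insertion time. We quote these results from their abstract, and our proofs do not use them.

The best upper bound we know of in the standard setting is $O((\log\log n)^2/\log\log\log n)$ per operation [BF, AT]. It holds in the worst case on the word RAM. For arbitrary word size, Pagh [Pag] obtains $(\log\log n)^{O(1)}$ lookup time with $(\log n)^{O(1)}$ update time.

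### New results

Call a deterministic dictionary a *$(\tau,t)$-dictionary*, for $\tau,t\ge1$, if:

- every sequence of at most $n$ insertions makes at most $\tau n$ writes in total, and
- every lookup reads at most $t$ cells and writes none.

Insertions may read the whole memory for free.

**Theorem 1.** There is an absolute constant $C$ such that every $(\tau,t)$-dictionary satisfies
$$C^{\,t}\ \ge\ \min\left\{\frac{\log n}{\log(2w\tau)},\ \frac{\log(u/n)}{\log(2w\tau s/n)}\right\}.$$

**Corollary 2.** Fix $\delta\in(0,1)$ and let $w\le 2^{(\log n)^{1-\delta}}$. Suppose that either

- $u\ge n^{1+\delta}$ and $s\le n\,2^{(\log n)^{1-\delta}}$, or
- $\log u\ge(\log n)^{1+\delta}$ and $s=n^{O(1)}$.

Then every deterministic dictionary makes $\Omega(n\log\log n)$ probes on some sequence of at most $n$ insertions and $n$ lookups, starting from the empty set. This holds even if lookups may write.

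**Theorem 3.** For every fixed $\eta>0$ there is a deterministic cell-probe structure for $w$-bit keys that uses $O(n)$ cells and supports insertions, lookups and predecessor queries with $O((\log w)^{1+\eta})$ probes. The bound is amortized for insertions and worst-case for queries.

Hence the amortized cell-probe complexity of deterministic dictionaries in the standard setting is $(\log\log n)^{1+o(1)}$. For the resources counted in Theorem 1, we obtain the answer up to a constant factor.

**Theorem 4.** Let $u=n^{1+\Theta(1)}$, $w=\Theta(\log n)$ and $\log^2n\le\tau\le\sqrt n$. With $O(n\log^2 n)$ cells and $O(\tau)$ amortized writes per insertion, the optimal lookup time is $\Theta(\log(\log n/\log\tau))$.

When reads by insertions are also charged, a factor $(\log\log n)^{o(1)}$ remains between our bounds. We do not claim word-RAM implementations of the upper bounds. The lower bounds do apply to the word RAM.

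### Method and credit

One step of our proof resembles the information-transfer argument of Pătraşcu and Demaine [PD], as used by Clifford and Jalsenius [CJ] for online convolution and multiplication. One replays the algorithm with a time interval skipped. Whatever the replay gets wrong must have been supplied by cells written in that interval.

Those proofs use a fixed input distribution. That cannot work here, because hashing is fast on every fixed distribution. We use a similar replay to steer an adversary instead. Since an interval writes few cells, the dictionary must *commit* to a short list of cells for each key, and in every possible future most lookups must visit their list (Section 3).

The adversary then concentrates on keys whose lists meet a random sample of cells. This confines, or *pins*, one more of the $t$ lookup probes to a small set of cells. Earlier pinned probes stay pinned, while later ones may be lost (Section 4). The set of pinned probes therefore increases like a $t$-bit counter, and $2^t$ rounds give a contradiction.

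We also use the shrinking epochs of Fredman and Saks [FS] and cell sampling [PTW, Lar]. The choice between recording popular cells and sampling unpopular ones is inspired by the predecessor lower bound of Pătraşcu and Thorup [PT].

## 2. Setup for the lower bound

Fix a $(\tau,t)$-dictionary. By changing $C$, we may assume that $n$ is a power of two and $\tau$ is an integer.

Pad every lookup to exactly $t$ probes. For a given memory, let $a_1(y),\dots,a_t(y)$ be the addresses read by the lookup of $y$. The memory *accepts* $y$ if the answer is "present", and otherwise *rejects* it. Extend the lookup algorithm arbitrarily to memories that never arise.

### Parameters

Put
$$K=2^t,\qquad h=(t+1)K,\qquad \bar\tau=4^{h+1}\tau,\qquad D=1+t(t+1)(\bar\tau+2),$$
$$\kappa=8t^2D,\qquad \varepsilon=\kappa^{-K}/10,\qquad \ell=(\bar\tau+2)/\varepsilon .$$
Let $\gamma$ be the least power of two with $\gamma\ge 6wt^2\ell^3/\varepsilon$. Put
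$$m_j=\frac{n}{4\gamma^{2(j-1)}}\quad(1\le j\le h+1),\qquad q_r=\big(\gamma^{2h}\big)^{8^{t-r}}\quad(0\le r\le t).$$
Thus $q_{r-1}=q_r^8$ and $q_t\ge\gamma^8$. For $1\le r\le t$ we have
$$\sum_{1\le i<r}\frac1{q_i}\le 2q_r^{-8},\qquad \prod_{i\ge r}q_i\le q_r^2. \tag{1}$$

The definitions give $\log q_0=2^{O(t)}\log(2w\tau)$. So if Theorem 1 fails for a sufficiently large $C$, then
$$n\ge q_0\qquad\text{and}\qquad u/n\ge (q_0s/n)^K. \tag{2}$$
We assume (2) and derive a contradiction.

### Epochs

A *history* is a sequence of at most $n$ keys to be inserted. A repeated key is skipped. The first lemma removes amortization.

**Lemma 5.** An adversary can run $h$ epochs, where epoch $j$ inserts an arbitrary, adaptively chosen batch of $m_j$ keys followed by some extra keys, so that the following holds. Let $M_j$ be the memory after epoch $j$, and $M_0$ the initial memory. Then for all $j\le j'\le h$, the memories $M_{j-1}$ and $M_{j'}$ differ in at most $\bar\tau m_j$ cells. At most $n$ keys are inserted in total.

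*Proof.* Call a history *$j$-calm* if its length is at most $n-3m_j$ and every extension by at most $3m_j$ keys causes at most $4^j\tau m_j$ further writes. The empty history is $1$-calm.

Start epoch $j$ from a $j$-calm history and insert the batch. While there is an extension by at most $3m_{j+1}$ keys that causes more than $4^{j+1}\tau m_{j+1}$ writes, perform one.

This happens fewer than $\gamma^2/4$ times. Otherwise the batch and the first $\gamma^2/4$ extensions would contain at most $2m_j$ keys and cause more than $4^j\tau m_j$ writes. So the epoch contains at most $2m_j$ keys and ends in a $(j+1)$-calm history.

Epochs $j,\dots,h$ together contain at most $3m_j$ keys, so $j$-calmness gives the claim. ∎

We group the epochs into $K$ *phases* of $t+1$ consecutive epochs each.

## 3. Information transfer forces a commitment

A *patch* $Z$ is a set $Q$ of cells together with contents for them. Its size is $|Q|$. We write $M[Z]$ for the memory $M$ overwritten by $Z$.

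Fix a distribution $\nu$ on keys and an epoch $j$. Write $m=m_j$. A patch is *small* if its size is at most $b=(t+2)m/\gamma$. A small patch will hold, among other things, everything changed after epoch $j$. Running a lookup on $M_{j-1}[Z]$ is then a replay with epoch $j$ skipped.

For a small patch $Z$ on the cell set $Q$, make the following definitions.

- $\pi_Z(y)$ is the set of cells outside $Q$ read by the lookup of $y$ in $M_{j-1}[Z]$.
- A cell $c$ is *$Z$-light* if $\nu\{y:c\in\pi_Z(y)\}\le 1/(t\ell^3m)$.
- $Y_Z$ is the set of keys $y$ that $M_{j-1}[Z]$ rejects and for which every cell of $\pi_Z(y)$ is $Z$-light.

None of these depends on the batch of epoch $j$. Once that epoch has been run, call $Z$ *valid* if $M_j[Z]$ accepts every key of the batch.

**Lemma 6.** There is a batch for epoch $j$ after which one can assign to each key $y$ a set of cells $L_j(y)$ such that
$$|L_j(y)|\le t\ell,\qquad \mathbb E_{y\sim\nu}|L_j(y)|\le t(\bar\tau+2),$$
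and every valid small patch $Z$ satisfies
$$\nu\{y\in Y_Z:\ \pi_Z(y)\cap L_j(y)=\emptyset\}\le\varepsilon. \tag{3}$$

*Proof.* A sequence of at most $\ell$ small patches defines a set $L(y)$ and a count $d(y)$ for each key, as follows. Start with $L(y)=\emptyset$ and $d(y)=0$, and scan the patches in order. Whenever $y\in Y_Z$ and $\pi_Z(y)\cap L(y)=\emptyset$, add $\pi_Z(y)$ to $L(y)$ and increase $d(y)$ by one.

Then $|L(y)|\le t\,d(y)\le t\ell$. Only light cells are added, so every cell $c$ satisfies
$$\nu\{y:c\in L(y)\}\le 1/(t\ell^2m).$$

*Choosing the batch.* Fix a sequence with $\mathbb E_\nu d\ge\bar\tau+2$, and draw $x_1,\dots,x_m$ independently from $\nu$. Let $\xi_i=d(x_i)$ if $L(x_i)$ is disjoint from $L(x_1),\dots,L(x_{i-1})$, and let $\xi_i=0$ otherwise.

The earlier sets contain at most $mt\ell$ cells. Conditioned on the earlier keys, an intersection therefore has probability at most $1/\ell$. So $\xi_i\in[0,\ell]$ has conditional expectation at least $\bar\tau+1$. The Azuma–Hoeffding inequality gives
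$$\Pr\Big[\sum_i\xi_i\le\bar\tau m\Big]\le e^{-2m/\ell^2}\le e^{-4wb\ell},$$
where we used $\gamma\ge2w(t+2)\ell^3$.

There are at most $(s2^w+1)^b\le2^{3wb}$ small patches, and hence at most $2^{4wb\ell}$ sequences. By a union bound, some batch has $\sum_i\xi_i>\bar\tau m$ for *every* sequence with $\mathbb E_\nu d\ge\bar\tau+2$. Use this batch.

*Counting the transfer.* Let $W$ be the set of cells where $M_{j-1}$ and $M_j$ differ, so $|W|\le\bar\tau m$. Suppose $Z$ is valid and $x_i\in Y_Z$. Then $M_{j-1}[Z]$ rejects $x_i$ and $M_j[Z]$ accepts it. Hence $\pi_Z(x_i)$ contains a cell of $W$.

For a sequence of valid patches, $\sum_i\xi_i$ therefore counts pairwise disjoint sets that each meet $W$. Thus $\sum_i\xi_i\le\bar\tau m$. By the choice of batch, every sequence of at most $\ell$ valid small patches has $\mathbb E_\nu d<\bar\tau+2$.

*Choosing the lists.* Start with the empty sequence. While some valid small patch violates (3) for the current $L$, append it. Each step increases $\mathbb E_\nu d$ by more than $\varepsilon$. Since $\ell\varepsilon=\bar\tau+2$, the process stops after fewer than $\ell$ steps. Let $L_j$ be the final $L$. ∎

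Write $\|\nu\|_\infty=\max_y\nu(y)$.

**Lemma 7 (commitment).** Suppose $n\|\nu\|_\infty\le\varepsilon$. The adversary can run a phase and then choose sets of cells $L(y)$ with
$$0\in L(y),\qquad |L(y)|\le\gamma,\qquad \mathbb E_\nu|L(y)|\le D, \tag{4}$$
so that the following holds. Let $M$ be the final memory $M_h$ under any continuation of the epochs, and let $P$ be any set of at most $2n/q_t$ cells. Then, outside a set of keys of $\nu$-measure at most $(2t+3)\varepsilon$, the lookup of $y$ in $M$ reads a cell of $L(y)\setminus P$.

*Proof.* Apply Lemma 6 with $\nu$ in each of the $t+1$ epochs of the phase. Let $L(y)=\{0\}\cup\bigcup_jL_j(y)$. Then (4) holds.

Fix $M$ and $P$. Let $p(c)$ be the probability that the lookup of $y\sim\nu$ in $M$ reads cell $c$, so $\sum_cp(c)\le t$. For an epoch $j$ of the phase, let
$$Q_j=P\ \cup\ \{c:p(c)>\gamma/m_j\}\ \cup\ \{c: M\text{ and }M_j\text{ differ at }c\}.$$
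The three sets have sizes at most $m_j/\gamma$, $tm_j/\gamma$ and $\bar\tau m_{j+1}\le m_j/\gamma$. So the restriction $Z_j$ of $M$ to $Q_j$ is a small patch. It is valid because $M_j[Z_j]=M$.

Call a cell *$j$-bad* if it is not $Z_j$-light, or if $M_{j-1}$ and $M_j$ differ there. There are at most $(t^2\ell^3+\bar\tau)m_j$ such cells. Discard the following keys.

1. Keys accepted by $M$. Their measure is at most $n\|\nu\|_\infty\le\varepsilon$.
2. For each $j$, keys whose lookup in $M$ reads a $j$-bad cell with $p(c)\le1/(\gamma m_j)$. Their measure is at most $(t^2\ell^3+\bar\tau)/\gamma\le\varepsilon$.
3. For each $j$, the keys in the set (3) for $Z_j$. Their measure is at most $\varepsilon$.

The total measure discarded is at most $(2t+3)\varepsilon$.

Let $y$ be a remaining key. The $t+1$ intervals $\big(1/(\gamma m_j),\,\gamma/m_j\big]$ are disjoint, and the lookup of $y$ reads at most $t$ cells. So for some $j$, none of these cells has $p(c)$ in the $j$-th interval.

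Every cell that the lookup reads outside $Q_j$ then has $p(c)\le1/(\gamma m_j)$, and hence is not $j$-bad. It follows that the lookup runs identically in $M$ and in $M_{j-1}[Z_j]$, and that $y\in Y_{Z_j}$. Since $y$ survived step 3, it reads a cell of $L_j(y)$ outside $Q_j\supseteq P$. ∎

## 4. Pinning one more probe

A *pinning* consists of a set $\sigma\subseteq\{1,\dots,t\}$ and, for each $i\in\sigma$, a set $P_i$ of at most $n/q_i$ cells. A key $y$ *obeys* the pinning in a given memory if $a_i(y)\in P_i$ for all $i\in\sigma$. Put $\theta_i=q_i^{-3}$.

The adversary must choose its next distribution without knowing the final memory. To take a union bound over final memories, we need a test for "probe $r$ is concentrated on few cells" that depends on only a small part of the memory.

### A local test

Fix a memory, a pinning, an index $r\notin\sigma$ and a distribution $\mu$ on keys. Let
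$$J=\{1,\dots,r-1\}\setminus\sigma,\qquad V=\{y:\ a_i(y)\in P_i\text{ for all }i\in\sigma\text{ with }i<r\}.$$
Let $R=(R_1,\dots,R_t)$ be random sets of cells, where each cell belongs to $R_i$ with probability $1/q_i$, all independently. Define
$$g(y)=\prod_{i\in J}q_i\,\mathbf 1[a_i(y)\in R_i],\qquad \hat\mu(S)=\sum_{y\in S}\mu(y)g(y).$$
Then $\mathbb E_R\,g(y)=1$ and $\mathbb E_R\,\hat\mu(S)=\mu(S)$. Finally, let
$$\Gamma(y)=\{y'\in V:\ a_r(y')=a_r(y),\ \text{and }a_i(y')\ne a_i(y)\text{ for all }i\in J\},$$
$$\Phi(\mu)=\min\Big\{2,\ \sum_{y\in V}\mu(y)\,g(y)\,\mathbf 1\big[\hat\mu(\Gamma(y))\ge\theta_r/4\big]\Big\}.$$
An *$i$-class* of a set of keys is a nonempty class of its partition by the value of $a_i$.

**Lemma 8.**

(a) For fixed $R$, the value $\Phi(\mu)$ depends on the memory only through the cells in $R_i$ for $i\in J$, and in $P_i$ for $i\in\sigma$ with $i<r$.

(b) Let $P_\mu=\{e:\mu\{y:a_r(y)=e\}\ge\varepsilon\theta_r\}$. Then
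$$\mathbb E_R\,\Phi(\mu)\le\mu\{y\in V:a_r(y)\in P_\mu\}+4\varepsilon.$$

(c) Let $G\subseteq V$. Suppose every $r$-class of $G$ has $\mu$-measure at least $\theta_r$, and for each $i\in J$ every $i$-class of $G$ has $\mu$-measure less than $\theta_i$. Then $\mathbb E_R\,\Phi(\mu)\ge\mu(G)/4$.

*Proof.* (a) Take two memories that agree on these cells. By induction on the probe index, a key satisfies "$y\in V$ and $g(y)\neq0$" in one memory exactly when it does in the other. In that case $a_1(y),\dots,a_r(y)$ are the same in both. Only such keys contribute to $\Phi$.

(b) The variables $g(y)$ and $\hat\mu(\Gamma(y))$ are independent, because they depend on disjoint sets of indicators $\mathbf 1[c\in R_i]$. Hence
$$\mathbb E_R\,\Phi(\mu)\le\sum_{y\in V}\mu(y)\Pr[\hat\mu(\Gamma(y))\ge\theta_r/4].$$
If $a_r(y)\notin P_\mu$, then $\mu(\Gamma(y))<\varepsilon\theta_r$, and Markov's inequality bounds the probability by $4\varepsilon$.

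(c) If $a_i(y)\ne a_i(y')$ for all $i\in J$, then $g(y)$ and $g(y')$ are independent. If their first agreement within $J$ is at index $i$, then $\mathbb E[g(y)g(y')]\le q_i^2$ by (1). So every $S\subseteq G$ satisfies
$$\operatorname{Var}\hat\mu(S)\le\mu(S)\sum_{i\in J}\theta_iq_i^2\le2\mu(S)q_r^{-8}. \tag{5}$$

For $y\in G$, the set $S=\Gamma(y)\cap G$ has measure at least $\theta_r-\sum_{i\in J}\theta_i\ge\theta_r/2$. By Chebyshev's inequality,
$$\Pr[\hat\mu(\Gamma(y))<\theta_r/4]\le 8q_r^{-8}/\mu(S)\le16q_r^{-5}\le1/2.$$

Let $\Phi'$ be the part of the sum defining $\Phi$ that comes from $y\in G$. By the independence noted in (b), $\mathbb E\,\Phi'\ge\mu(G)/2$. Since $\Phi'\le\hat\mu(G)$ and $\mu(G)\le1$,
$$\Phi(\mu)\ge\Phi'-\max\{0,\hat\mu(G)-2\}\ge\Phi'-(\hat\mu(G)-\mu(G))^2 .$$
Take expectations and apply (5). ∎

### The next distribution

**Lemma 9.** Let $\nu$ and $L$ satisfy (4). There is a distribution $\nu'$, depending only on $\nu$ and $L$, such that $\|\nu'\|_\infty\le(q_0s/n)\|\nu\|_\infty$ and the following holds.

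Take any memory $M$ that differs from $M_0$ in at most $\tau n$ cells, and any pinning $(\sigma,(P_i))$. Let $A$ be the set of keys $y$ that obey the pinning in $M$ and have $a_i(y)\in L(y)$ for some $i\notin\sigma$. If $\nu(A)>0$, then for some $r\notin\sigma$ there is a pinning with index set
$$\sigma'=\{i\in\sigma:i<r\}\cup\{r\}$$
that is obeyed in $M$ with $\nu'$-probability at least $\nu(A)/(4t^2D)-9\varepsilon$.

*Proof.* **Step 1: the construction.** For a cell $c$, let $F_c=\{y:c\in L(y)\}$. Keep only the cells with $\nu(F_c)\ge\varepsilon/s$. Let $\Lambda$ be the sum of $\nu(F_c)$ over kept cells. By (4), $1\le\Lambda\le D$.

Define a distribution on kept cells by $\lambda(c)=\nu(F_c)/\Lambda$. Let $\nu_c$ be $\nu$ conditioned on $F_c$. For each $r\in\{1,\dots,t\}$, draw a multiset $\mathcal B_r$ of $N_r=n/q_r^5$ independent samples from $\lambda$. Put
$$\nu^{(r)}=\frac1{N_r}\sum_{c\in\mathcal B_r}\nu_c,\qquad \nu'=\frac1t\sum_{r=1}^t\nu^{(r)}.$$

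**Step 2: fixing the samples.** Fix $r$. For each $R$, let $\mathcal F_R$ be the family of functions $c\mapsto\Phi(\nu_c)$ that arise from pinnings with $r\notin\sigma$ and from memories differing from $M_0$ in at most $n/q_r^7$ cells. Only the sets $P_i$ with $i<r$ matter. So by (1),
$$\log|\mathcal F_R|\le t+4wn/q_r^8+3wn/q_r^7\le n/q_r^6 .$$

Let $\mathrm{err}(R,\mathcal B_r)$ be the largest absolute difference, over $\mathcal F_R$, between the mean of a function under $\lambda$ and its average over $\mathcal B_r$. The functions take values in $[0,2]$. The standard maximal form of Hoeffding's inequality gives, for every $R$,
$$\mathbb E_{\mathcal B_r}\,\mathrm{err}(R,\mathcal B_r)\le\sqrt{2\ln(2|\mathcal F_R|)/N_r}\le2q_r^{-1/2}\le\varepsilon .$$
So with probability at least $1/2$ over $\mathcal B_r$,
$$\mathbb E_R\,\mathrm{err}(R,\mathcal B_r)\le2\varepsilon. \tag{6}$$

A binomial variable $X$ satisfies $\Pr[X\ge z]\le2^{-z}$ whenever $z\ge6\,\mathbb EX$. Since $s\le2^w$, with probability at least $3/4$ every cell $c$ occurs in $\mathcal B_r$ at most $6N_r\lambda(c)+w+2$ times.

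Fix each $\mathcal B_r$ to have both properties. Since $|L(y)|\le\gamma$,
$$\nu^{(r)}(y)\le\nu(y)\,\gamma\Big(\frac6\Lambda+\frac{(w+2)s}{\varepsilon N_r}\Big)\le\frac{q_0s}{n}\,\nu(y).$$
This proves the bound on $\|\nu'\|_\infty$.

**Step 3: choosing $r$.** Now let $M$ and the pinning be given. For a kept cell $c$, let
$$A_c=\{y\in A\cap F_c:\ a_i(y)=c\text{ for some }i\notin\sigma\}.$$
The sets $F_c$ of the cells not kept have total measure at most $\varepsilon$. Hence $\sum_c\nu(A_c)\ge\nu(A)-\varepsilon$, and
$$\mathbb E_{c\sim\lambda}\,\nu_c(A_c)\ge\nu(A)/D-\varepsilon.$$

Decompose $A_c$ by going through the indices $r\notin\sigma$ in increasing order. At index $r$, remove all $r$-classes of the current remainder that have $\nu_c$-measure at least $\theta_r$, and call their union $G_{c,r}$. By construction, $G_{c,r}$ satisfies the hypothesis of Lemma 8(c) with $\mu=\nu_c$.

Every key left at the end has $a_i(y)=c$ for some $i\notin\sigma$. For each $i$, the keys left with $a_i(y)=c$ have measure less than $\theta_i$. So the final remainder has measure at most $\sum_i\theta_i\le\varepsilon$. Consequently some $r\notin\sigma$ satisfies
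$$\mathbb E_{c\sim\lambda}\,\nu_c(G_{c,r})\ge\big(\nu(A)/D-2\varepsilon\big)/t.$$
For this $r$, Lemma 8(c) gives
$$\mathbb E_R\,\mathbb E_{c\sim\lambda}\,\Phi(\nu_c)\ge\frac{\nu(A)}{4tD}-\varepsilon. \tag{7}$$

**Step 4: passing to the sample.** Let $M^R$ agree with $M$ on the cells named in Lemma 8(a), and with $M_0$ elsewhere. Then $M^R$ and $M$ give the same function $c\mapsto\Phi(\nu_c)$.

The expected number of cells where $M^R$ differs from $M_0$ is at most $\sum_{1\le i<r}\tau n/q_i\le2\tau n/q_r^8$. By Markov's inequality, the function belongs to $\mathcal F_R$ except with probability $2\tau/q_r\le\varepsilon$ over $R$. Using (6), (7) and $0\le\Phi\le2$, we obtain
$$\frac1{N_r}\sum_{c\in\mathcal B_r}\mathbb E_R\,\Phi(\nu_c)\ge\frac{\nu(A)}{4tD}-5\varepsilon .$$

Let $P_r=\bigcup_{c\in\mathcal B_r}P_{\nu_c}$, in the notation of Lemma 8(b). Then $|P_r|\le N_r/(\varepsilon\theta_r)\le n/q_r$. By Lemma 8(b),
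$$\nu^{(r)}\{y\in V:a_r(y)\in P_r\}\ge\frac{\nu(A)}{4tD}-9\varepsilon .$$
These are exactly the keys that obey the pinning $(\sigma',(P_i)_{i\in\sigma'})$. Since $\nu'\ge\nu^{(r)}/t$, the lemma follows. ∎

## 5. Proof of the lower bounds

**Proof of Theorem 1.** Let $\nu_0$ be uniform on $[u]$. For $i=0,\dots,K-1$, run a phase using Lemma 7 with $\nu_i$, and then obtain $\nu_{i+1}$ from Lemma 9. The hypothesis of Lemma 7 holds each time, since (2) gives
$$n\|\nu_i\|_\infty\le(n/u)(q_0s/n)^{K-1}\le1/q_0\le\varepsilon .$$

Let $M$ be the final memory. It differs from $M_0$ in at most $\tau n$ cells. Define the *value* of a pinning to be $\sum_{r\in\sigma}2^{t-r}$.

We claim that for each $0\le i\le K$, some pinning of value at least $i$ is obeyed in $M$ with $\nu_i$-probability at least $\kappa^{-i}$. For $i=0$, take the empty pinning.

Suppose the claim holds for some $i<K$. The set $P=\bigcup_{r\in\sigma}P_r$ has at most $2n/q_t$ cells. If a key obeys the pinning and reads a cell of $L(y)\setminus P$, it does so at an index outside $\sigma$. So by Lemma 7, the set $A$ of Lemma 9 has
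$$\nu_i(A)\ge\kappa^{-i}-(2t+3)\varepsilon>0 .$$

Lemma 9 now gives a new pinning. Its value is strictly larger, because it gains $2^{t-r}$ and loses only smaller powers of two. It is obeyed with $\nu_{i+1}$-probability at least
$$\frac{\kappa^{-i}}{4t^2D}-10\varepsilon=2\kappa^{-(i+1)}-\kappa^{-K}\ge\kappa^{-(i+1)} .$$

This proves the claim. For $i=K$ it yields a pinning of value at least $2^t$, which is impossible. ∎

**Proof of Corollary 2.** Suppose every sequence of at most $n$ insertions and $n$ lookups costs at most $Tn$ probes, where $T$ is a positive integer.

Modify the dictionary as follows. Initially, and after each insertion, check whether some lookup would now cost more than $T$ probes. If so, execute the least such lookup, with its writes, and repeat. The check is free, since insertions may read the whole memory.

Along any history, fewer than $n$ lookups are executed in this way, because the first $n$ would cost more than $Tn$. So the modified insertions make at most $Tn$ writes in total. In each resulting state, every lookup answer is determined by at most $T$ reads, and the lookup's writes can be omitted.

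We have obtained a $(T,T)$-dictionary. If $T>\log n$ we are done. Otherwise both ratios in Theorem 1 are $\Omega((\log n)^\delta)$, so $T=\Omega(\log\log n)$. ∎

## 6. Upper bounds

Notation in this section is independent of Sections 2–5. We use two standard tools.

**Static tables [FKS].** A set of $m$ keys with associated values, each of $O(w)$ bits, can be stored in $O(m)$ cells with $O(1)$-probe lookups. Since computation is free, the table can be built deterministically with $O(m)$ probes.

**The logarithmic method [BS].** To store up to $B^R$ keys, keep levels $1,\dots,R$. At the $N$-th insertion, take the least $j\ge1$ such that $B^{R-j}$ divides $N$. Merge the new key and levels $j,\dots,R$ into a new level $j$. Level $j$ holds at most $B^{R-j+1}$ keys, so the levels built during $N$ insertions have total size at most $NRB$.

### 6.1 Proof of Theorem 4

The lower bound is Theorem 1. For the upper bound, use the logarithmic method with $B=\lfloor\tau/\log n\rfloor$ and $R=\lceil\log_Bn\rceil=O(\log n/\log\tau)$. Store each level in a static table. We will find a key's level by binary search.

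Fix a family of $n^2$ functions $[u]\to[n]$ such that, for every set of at most $n$ keys, some member sends only $O(\log n)$ of the keys to each value. A random family works: each function suits a given set with probability at least $1/2$, and there are fewer than $2^{n^2}$ sets.

For each $j<R$, call the keys in levels $1,\dots,j$ *old* and the other stored keys *new*. Keep an array of $n$ slots, each of $O(\log n)$ cells. Also keep the index of a function in the family that suits the old keys. Maintain these as follows.

- When the old set changes, there are no new keys. Clear the slots in use and choose a new function. The reads needed for this are free.
- When a new key arrives, mark its slot as in use. Store there a static table of the old keys that map to that slot.

A stored key is new exactly when its slot is in use and the key is absent from that slot's table. This test takes $O(1)$ probes. Binary search over $j$ finds the only level that can contain the query, and we look the query up there.

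Lookups take $O(\log R)$ probes. Insertions make $O(RB+R\log n)=O(\tau)$ amortized writes. The space is $O(Rn\log n)=O(n\log^2n)$. ∎

### 6.2 Proof of Theorem 3

We now charge for reads as well. We build tries from dictionaries and dictionaries from tries, and each round improves the exponent of the query time.

Throughout, $w$ is sufficiently large and $B\ge w$ is a power of two. Keys, values and strings have $O(w)$ bits, and capacities are $2^{O(w)}$. Constants may depend on the constants hidden in these bounds. This is harmless, because for fixed $\eta$ we compose a bounded number of constructions. Memory is initially zero and is allocated from a counter. Each allocated cell is charged as one probe, so space is bounded by total insertion cost.

Call a nondecreasing function $f\ge1$ *achievable* if there is a constant $c\ge1$ with the following property. For all $B$ and $k\ge1$, there is an insert-only dictionary with associated values, of capacity $B^{2^k}$, in which

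- the first $N$ insertions cost $O(NB^c)$ probes, for every $N$ up to the capacity, and
- every lookup costs $O(f(k))$ probes.

The logarithmic method with static tables shows that $f(k)=2^k$ is achievable.

**Lemma 10.** Let $f$ be achievable. There is a constant $c_0$ with the following property. Let $r\le k$ be a power of two, and put
$$g=\Big\lceil\max_{1\le z\le r}f(z+c_0)/z\Big\rceil.$$
One can maintain a trie under up to $B^{2^k}$ insertions of strings of length at most $L=2^l$ over $[B]$, at amortized cost $B^{O(1)}$. The deepest trie node on the path of a query string of length $L$ can be found with
$$O\big(gk\log^2(2r)+(1+k/r)(l+1)\log(2r)\big)$$
probes.

*Proof.* **The structure.** Each node $v$ stores an array of child pointers and the number $n_v$ of inserted strings passing through it. Its *rank* $\rho(v)$ is the least $\rho\ge0$ with $n_v\le B^{2^\rho}$. Ranks lie in $\{0,\dots,k\}$ and do not increase down a path. Such doubly exponential size classes also underlie exponential search trees [AT].

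For $z=1,2,4,\dots,r$, node $v$ has a dictionary $T_{v,z}$. It contains every proper descendant $v'$ with $\rho(v)-\rho(v')<z$, and maps the string of $v'$ to its address.

Write $\rho=\rho(v)$. The dictionary has at most $Ln_v\le B^{2^{\rho+2}}$ entries. Implement it using the achievability of $f$, with base
$$B'=B^{2^{\rho'}},\qquad \rho'=\max\{0,\ \rho-z-\lceil\log c\rceil\}.$$
Lookups cost $O(f(z+c_0))$, where $c_0=\lceil\log c\rceil+2$. This is $O(1)$ for $z=1$, and $O(gz)$ in general.

The amortized cost of inserting $v'$ is $O(B'^c)=O(B^cn_{v'})$. Indeed, if $\rho'>0$ then $B'^c\le B^{2^{\rho-z}}<n_{v'}$, because $\rho(v')>\rho-z$.

**Insertions.** Walk down the path, creating nodes and updating counters. If a node is new or its rank has changed, rebuild its dictionaries by traversing its subtree. The traversal costs $O(LBn_v)$. For every other node on the path, insert the path nodes that newly qualify for its dictionaries.

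Each node is rebuilt at most $k+1$ times. A node $v'$ is inserted at most once for each choice of ancestor, rank of that ancestor, and $z$. After $N$ insertions we have $\sum_vn_v\le(L+1)N$. Since $L,k=O(B)$, the total cost is $NB^{O(1)}$.

**Queries.** Let $v_d$ be the node for the length-$d$ prefix of the query, if it exists. We traverse the dyadic intervals of $[0,L]$ recursively. The interval $[0,L]$ has depth $1$, its halves have depth $2$, and so on. We enter an interval $[d,d']$ of depth $b$ knowing $v_d$, and try to find $v_{d'}$.

- If $d'=d+1$, follow the child pointer. If it is missing, end the whole search and output $v_d$.
- Otherwise, look up the length-$d'$ prefix in $T_{v_d,1}$. Then try $T_{v_d,z}$ for $z=2,4,\dots,r$, for as long as $gz$ divides $b$. Return at the first success. If there is none, visit the two halves in order.

If the traversal reaches $v_L$, output it.

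Define the *drop* of a visited interval to be $\rho(v_d)-\rho(v_{d'})$, or $\infty$ if $v_{d'}$ does not exist. A lookup with parameter $z$ succeeds exactly when the drop is less than $z$. Finite drops of non-overlapping intervals sum to at most $k$. We bound the cost by the size of the drop.

*Drop at least $r$.* Each depth has at most $1+k/r$ such visited intervals, since at most one has infinite drop. A parameter $z\ge2$ is used at no more than $(l+1)/(gz)$ depths. The total cost is $O((1+k/r)(l+1)\log(2r))$.

*Drop in $[e,2e)$, for $e=1,2,4,\dots,r/2$.* Such an interval cannot contain two non-overlapping intervals of the same kind. So these intervals form at most $k/e$ nested chains, each occupying consecutive depths.

A lookup with $z=2e$ succeeds. Hence a chain ends no later than its first depth divisible by $2ge$, and has at most $2ge$ members. It uses each parameter $2\le z\le2e$ at most $2e/z$ times, and never uses a larger one. A chain therefore costs $O(ge\log(2r))$. Summing over chains and over $e$ gives $O(gk\log^2(2r))$.

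*Drop zero.* Such an interval costs $O(1)$. It is either $[0,L]$ or a half of an interval already counted. ∎

Below we pad query strings to a power-of-two length. No stored string is longer than the unpadded query, so this does not change the answer.

**Lemma 11.** For every $\alpha>1$, the function $k^\alpha$ is achievable.

*Proof.* We first reduce a dictionary of capacity $B^R$, where $R=2^k$, to a trie of capacity $B^{2R}$ on strings of length $O(R^2)$.

If $R^2\log B>w$, the keys are already such strings, and we store the values at the leaves.

Otherwise, use the logarithmic method. For each level $j$, record the time $t_j$ of its last rebuild and a prime $p_j$ such that reduction modulo $p_j$ is injective on that level. Initially $t_j=0$ and $p_j=2$. The product of the pairwise differences of the level's keys has $O(wB^{2R})$ bits, so some prime of $O(R\log B)$ bits works. All $R$ records together occupy $O(R^2\log B)=O(w)$ bits and can be read with $O(1)$ probes.

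Encode $\beta_j(x)=(t_j,\ x\bmod p_j)$ as a block of fixed length $O(R)$ over $[B]$. When level $j$ is rebuilt, insert $\beta_1(x)\cdots\beta_j(x)$ into the trie for each of its keys $x$. Attach $x$ and its value to the last node of this string. That node is new, because $t_j$ is new and the residues are distinct. Old strings are left in place. So $N$ dictionary insertions cause at most $NRB\le B^{2R}$ trie insertions.

Each node also points to a sorted array of the at most $R$ keys attached to it or to its ancestors, with their values. Keys are attached only to new nodes, so these arrays never change.

To look up $x$, find the deepest node on the path of $\beta_1(x)\cdots\beta_R(x)$, and search its array with $O(k)$ probes. If $x$ is in level $j$, its first $j$ blocks have not changed since that level was built, so $x$ is found. The arrays contain only inserted keys, so there are no false positives.

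Now apply Lemma 10 with $k+1$ in place of $k$ and with $l=2k+O(1)$. From any achievable $f$ we obtain a dictionary with amortized insertion cost $B^{O(1)}$ and lookup cost
$$O\big(gk\log^2(2r)+(k^2/r)\log(2r)\big).$$

Taking $f(k)=2^k$ and $r=1$ shows that $k^2$ is achievable. Next suppose $k^\alpha$ is achievable, with $\alpha>1$. Take $r=\Theta(k^{1/\alpha})$, so that $g=O(r^{\alpha-1})$. The lookup cost becomes $O(k^{2-1/\alpha}\log^2(2k))$.

Hence the infimum $\alpha_*$ of the achievable exponents above $1$ satisfies $\alpha_*\le2-1/\alpha_*$. This says $(\alpha_*-1)^2\le0$, so $\alpha_*=1$. ∎

**Completing the proof.** Let $B$ be the least power of two with $B\ge w$. View keys as strings over $[B]$, and take the least $k\ge1$ with $B^{2^k}\ge n$. Then $k,l=O(\log w)$.

Apply Lemma 10 with $f(k)=k^{1+\eta/2}$ and $r=\Theta(k)$. This gives a trie with search cost $O((\log w)^{1+\eta})$ and amortized insertion cost $O(B^{c'})$, for some constant $c'$.

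To support predecessor queries, link the leaves in sorted order. At each node, store a pointer to the least leaf below it. For each character $a$, also store the greatest leaf below it whose next character is less than $a$, if there is one. Maintaining this information costs $B^{O(1)}$ per insertion, which we absorb into $c'$. If a query leaves the trie at $v$ with next character $a$, its predecessor is the entry for $a$. If there is no such entry, it is the leaf preceding the least leaf below $v$.

Finally, use bucketing as in Willard [Wil]. Let $\Delta=B^{c'+1}$. Keep the keys in buckets of at most $2\Delta$ consecutive keys, each stored as a balanced search tree. When a bucket fills, split it in half and insert the first key of the upper half into the trie, with a pointer to its bucket. Keys smaller than all trie keys belong to the first bucket.

After $N$ insertions the trie has received at most $N/\Delta$ keys. So its insertions and the bucket splits take $O(N)$ probes and space in total. Apart from this, each operation performs one trie search and $O(\log\Delta)=O(\log w)$ probes in a bucket. ∎

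For membership, deletions can be added within the same amortized bound by marking deleted keys and rebuilding periodically.

## References

- **[AT]** A. Andersson, M. Thorup. Dynamic ordered sets with exponential search trees. *J. ACM* 54(3), 2007.
- **[BF]** P. Beame, F. Fich. Optimal bounds for the predecessor problem and related problems. *JCSS* 65(1), 2002.
- **[BS]** J. Bentley, J. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms* 1(4), 1980.
- **[CJ]** R. Clifford, M. Jalsenius. Tight cell-probe bounds for online integer multiplication and convolution. arXiv, 2011. Preliminary version in ICALP 2011.
- **[DKM+]** M. Dietzfelbinger, A. Karlin, K. Mehlhorn, F. Meyer auf der Heide, H. Rohnert, R. Tarjan. Dynamic perfect hashing: Upper and lower bounds. *SIAM J. Comput.* 23(4), 1994.
- **[FKS]** M. Fredman, J. Komlós, E. Szemerédi. Storing a sparse table with O(1) worst case access time. *J. ACM* 31(3), 1984.
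- **[FS]** M. Fredman, M. Saks. The cell probe complexity of dynamic data structures. STOC 1989.
- **[Lar]** K. G. Larsen. The cell probe complexity of dynamic range counting. STOC 2012.
- **[Pag]** R. Pagh. A trade-off for worst-case efficient dictionaries. *Nordic J. Computing* 7(3), 2000.
- **[PD]** M. Pătraşcu, E. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.* 35(4), 2006.
- **[PT]** M. Pătraşcu, M. Thorup. Time-space trade-offs for predecessor search. STOC 2006.
- **[PTW]** R. Panigrahy, K. Talwar, U. Wieder. Lower bounds on near neighbor search via metric expansion. FOCS 2010.
- **[Sun]** R. Sundar. A lower bound for the dictionary problem under a hashing model. FOCS 1991.
- **[Tho]** M. Thorup. Mihai Pătraşcu: Obituary and open problems. *SIGACT News* 44(1), 2013.
- **[Wil]** D. Willard. Log-logarithmic worst-case range queries are possible in space Θ(N). *Inf. Process. Lett.* 17(2), 1983.
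- **[YZ]** S. Yingchareonthawornchai, G. Zuzic. Constant-time dynamic dictionaries need randomness. arXiv:2612.15100, 2026.
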